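\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newcommand{\proofof}[1]{\par\smallskip\noindent{\it Proof of} \ref{#1}. }
\newcommand{\done}[1]{\hfill\fbox{\ref{#1}}\par\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\HH}{\mathcal H}
\newcommand{\es}{\mathfrak s}
\newcommand{\SFH}{{\rm SFH}}
\newcommand{\HFK}{\widehat{\rm HFK}}
\newcommand{\HF}{{\rm HF}}
\newcommand{\EH}{{\rm EH}}

\title{Floer Homology of Euler Structures on Handlebodies,\\
Torsion in Knot Floer Homology\\ and the Complexity of Tightness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\sc Abstract}. The Reidemeister torsion of Euler structures with
convex boundary tangency is the Euler characteristic of sutured Floer homology. We show
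that, already for handlebodies, the Floer group of a single Euler structure can be the
reduced homology of any finite simplicial complex. The construction is explicit at the
chain level and has three consequences. Deciding whether a closed contact 3-manifold is
tight is PSPACE-hard. Computing the knot Floer homology of a knot in $S^3$ is
PSPACE-complete. Every finite Abelian group is a direct summand of the integral knot Floer
homology of a knot in $S^3$.}

\vspace{.4cm}

\noindent{\small{\sc Mathematics Subject Classification (2020)}: 57K18, 57K33
(primary), 57Q10, 68Q17 (secondary).}

\section*{Introduction}

Much of the appeal of torsion invariants is that they can be computed. Benedetti and
Petronio~\cite{BP} extended Turaev's torsion of Euler structures to vector fields with
simple tangency to the boundary. They had two purposes: to extract torsion effectively
from finite combinatorial data, and to apply it to contact topology. Their invariant has
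since been refined, and we begin by recalling how.

A 3-manifold with a convex boundary pattern is essentially a sutured manifold $(M,\gamma)$.
To each Euler structure $\es$ on it Juh\'asz~\cite{Ju06} attached a group
$\SFH(M,\gamma,\es)$. Friedl, Juh\'asz and Rasmussen~\cite{FJR} showed that the Euler
characteristics of these groups are the coefficients of the maximal Abelian torsion. The
theory includes knot Floer homology~\cite{OSknot,Ra}, which refines the Alexander
polynomial. It also carries the contact invariant $\EH(\xi)$ of Honda, Kazez and
Mati\'c~\cite{HKM09}, whose non-vanishing proves that $\xi$ is tight. It is natural to ask
which groups occur, and how much of the effectiveness of torsion survives in Floer
homology and in contact topology. Our main results are the following.

\begin{teo}\label{main:tight}
It is {\rm PSPACE}-hard to decide whether the closed contact $3$-manifold supported by a
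given open book is tight. For contact handlebodies given by partial open books, both
tightness and the non-vanishing of $\EH$ are {\rm PSPACE}-hard.
\end{teo}

\begin{teo}\label{main:hfk}
Computing the dimensions of the groups $\HFK(K,i;\F)$, $i\in\Z$, from a diagram of a knot
$K\subset S^3$ is {\rm PSPACE}-complete under polynomial-time Turing reductions.
\end{teo}

\begin{teo}\label{main:torsion}
For every finite simplicial complex $X$ there is a knot $K\subset S^3$ such that
$\widetilde H_*(X;\Z)$ is a direct summand of $\HFK(K,g(K);\Z)$ and a subgroup of
$\HF^+(S^3_{+1}(K);\Z)$. In particular, every finite Abelian group occurs in the knot Floer
homology of a knot in $S^3$, and in $\HF^+$ of an integral homology sphere.
\end{teo}

Here $i$ is the Alexander grading and $g(K)$ is the genus. A (partial) open book is given
by a triangulated page, on which a basis of arcs and its image under the monodromy are
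drawn as simplicial paths.

Theorem~\ref{main:tight} implies that, unless ${\rm NP}={\rm PSPACE}$, neither tightness
nor overtwistedness has certificates that can be checked in polynomial time. The closest
earlier work is Honda's algorithm for tightness on handlebodies~\cite{Ho02}. It searches
an exponentially large graph of configurations, and it suggested to us the comparison
with reconfiguration problems. Wand~\cite{Wa} gave a criterion for tightness in terms of
open books, Plamenevskaya~\cite{Pl} an algorithm for the contact invariant, and Dynnikov
and Prasolov~\cite{DP} an algorithm for comparing Legendrian links in $S^3$. We know of no
published lower bound for the tightness problem.

Knot Floer homology is computable from grid diagrams~\cite{MOS}, and
Theorem~\ref{main:hfk} determines its complexity. By contrast, the Alexander polynomial is
computable in polynomial time, and the genus, which $\HFK$ detects, has short
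certificates~\cite{La}. As to Theorem~\ref{main:torsion}, Jabuka and Mark~\cite{JM} found
elements of finite order in the Floer homology of the product of a surface and a circle.
Whether they occur for knots in $S^3$, or for homology spheres, is an old question to which
we know no earlier answer.

All three theorems come from one family of Heegaard diagrams, made of polygons which touch
at their corners. Each contact between two polygons imposes a Boolean constraint on the
generators of the Floer complex. Complexes of the resulting kind also appear in extreme
Khovanov homology~\cite{GMS}. Our source of hardness is the constraint logic of Hearn and
Demaine~\cite{HD}, and the passage from handlebodies to closed contact manifolds relies on
the work of Baldwin and Sivek~\cite{BS1,BS2}.

Section~\ref{statements} defines the diagrams and states their properties.
Sections~\ref{sec:torsion}, \ref{sec:hfk} and~\ref{sec:tight} prove
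Theorems~\ref{main:torsion}, \ref{main:hfk} and~\ref{main:tight} respectively, and
Section~\ref{sec:example} contains two examples. Three technical proofs are postponed to
Section~\ref{proofs}.

We note some limits of these results. For tightness we prove only a lower bound.
Theorem~\ref{main:hfk} concerns the graded group, and we do not treat the total rank alone.
For homology spheres we obtain torsion in $\HF^+$, and make no claim about $\widehat\HF$.

\section{Main definitions and statements}\label{statements}

\paragraph{Euler structures and Floer homology.}
A {\em diagram} $\HH=(\Sigma,\alpha,\beta)$ consists of a compact connected oriented
surface with boundary and two transverse families of $n$ disjoint circles, such that
every component of $\Sigma\setminus\alpha$ and of $\Sigma\setminus\beta$ meets
$\partial\Sigma$. It defines a balanced sutured manifold $M(\HH)$, obtained from
$\Sigma\times[0,1]$ by attaching 2-handles along $\alpha\times\{0\}$ and
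$\beta\times\{1\}$, with sutures $\partial\Sigma\times\{1/2\}$. In the language
of~\cite{BP} the sutures are the convex tangency circles and $R_-,R_+$ are the white and
black regions. We usually omit the sutures from the notation.

We recall the definition of $\SFH(M(\HH))$ from~\cite{Ju06}. A {\em generator} is a set of
crossings containing exactly one point of each curve. A {\em domain} is an integer
combination of the components of $\Sigma\setminus(\alpha\cup\beta)$ which miss
$\partial\Sigma$. We call these components {\em tiles}. The orientation of $\Sigma$ divides
the quadrants at a crossing $p$ into two opposite {\em initial} ones and two opposite
{\em final} ones. Regard generators as functions on crossings with values in $\{0,1\}$. A
domain goes from $x$ to $x'$ if, at each $p$, its total multiplicity in the initial
quadrants minus that in the final quadrants equals $x(p)-x'(p)$. Two generators belong to
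the same Euler structure if and only if a domain joins them. The differential counts
holomorphic representatives of the non-negative domains of index one.

A {\em product disc} is a proper disc whose boundary crosses the sutures twice. We will use
the following results of Juh\'asz, with integer coefficients, for balanced sutured manifolds.
\begin{enumerate}
\item[(J1)] Decomposition along a product disc does not change $\SFH$
\cite[Lemma 9.13]{Ju06}.
\item[(J2)] If $S$ is a Seifert surface of a knot $K\subset S^3$ and $S^3(S)$ is the
complementary sutured manifold, then $\SFH(S^3(S))\cong\HFK(K,g(S))$
\cite[Theorem 1.5]{Ju08}.
\item[(J3)] If $M$ is taut then $\SFH(M)\ne0$. If $M$ is irreducible and $\SFH(M)\cong\Z$
then $M$ is a product \cite[Theorems 1.4 and 9.7]{Ju08}; see also~\cite{Ju10}.
\end{enumerate}

The next lemma, proved in Section~\ref{proofs}, contains all the analysis we need.

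\begin{lem}\label{tiles}
Suppose that the tiles of $\HH$ are embedded polygons, that no two of them share a side,
and that each has a corner which belongs to no other. Then $\HH$ is admissible and
$\partial x=\sum_U\pm x_U$. The sum is over the tiles $U$ all of whose initial corners
belong to $x$, and $x_U$ is obtained by replacing these corners with the final corners
of $U$.
\end{lem}

\paragraph{The diagram of a labelled graph.}
A {\em labelled graph} $G$ is a finite graph without loops, possibly with multiple edges,
in which each edge is labelled {\em cover} or {\em exclusion}. We also fix a cyclic order of
the edges at each vertex. A {\em solution} of $G$ is a set of vertices which contains at
least one end of each cover edge and at most one end of each exclusion edge. All our graphs
will have solutions.

For each vertex take an oriented polygon whose sides are labelled $\alpha$ and $\beta$
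alternately, so that its corners are alternately initial and final. Following the cyclic
order, reserve an initial corner for each incident cover edge and a final corner for each
incident exclusion edge. Between one reserved corner and the next leave four or five other
corners, as parity requires. We call such a run of corners a {\em stretch}. For an isolated
vertex take a square, whose four corners form one stretch.

Thicken each polygon slightly and prolong its sides to the boundary of the thickening. For
each edge of $G$, identify neighbourhoods of the two reserved corners so that the two
polygons become opposite quadrants at one crossing. The two corners have the same type, so
orientations match. If the resulting surface is disconnected, join its components by bands
away from the sides. We obtain a connected oriented surface $\Sigma_0$ with equally many
proper $\alpha$-arcs and $\beta$-arcs, each containing one or two sides. Close up each arc
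along the core of a new band of its own, keeping the surface oriented.

The result is a diagram $\HH(G)$, and we put $M(G)=M(\HH(G))$. Its tiles are the polygons,
which we identify with the vertices of $G$. It satisfies the assumptions of
Lemma~\ref{tiles}, and its size is linear in that of $G$.

\begin{lem}\label{bands}
Let $\HH$ be any diagram obtained from a surface $\Sigma_0$ with proper arcs by closing
each arc along its own band. Then $M(\HH)$ is the handlebody $\Sigma_0\times[0,1]$. Its
sutures are obtained from $\partial\Sigma_0\times\{1/2\}$ by band surgeries along the
$\alpha$-arcs in the lower half of the boundary and the $\beta$-arcs in the upper half.
\end{lem}

\proofof{bands}
Let $B$ be the band closing an $\alpha$-arc $a$. The union of $B\times[0,1]$ and the
corresponding 2-handle is a ball. It meets $\Sigma_0\times[0,1]$ in a disc, made of a
neighbourhood of $a\times\{0\}$ and the two feet of $B\times[0,1]$. The old sutures cross
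this disc in two short arcs, one in each foot. The new sutures run along the two sides of
$B$ from one foot to the other. This is the stated surgery, and $\beta$-arcs are
symmetric.\done{bands}

\paragraph{Generators.}
Two consecutive corners of a stretch are the only crossings on the curve which joins them.
So on each stretch a generator contains either exactly the initial corners or exactly the
final ones. We say that the stretch is {\em on} or {\em off} accordingly. A generator is
{\em uniform} if in each polygon all the stretches are in the same state. We record a
uniform generator by the set of polygons which are on.

\begin{lem}\label{generators}
\begin{enumerate}
\item The uniform generators are the solutions of $G$. They are precisely the generators of
one Euler structure $\es_G$.
\item Let $y$ be a set of vertices which spans a forest in $G$. If, for a generator, the
state is constant on each polygon outside $y$, then the generator is uniform.
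\end{enumerate}
\end{lem}

\proofof{generators}
Assign a state to each stretch, and let $c$ be a corner shared by $U$ and $V$. The
$\alpha$-curve through $c$ has two more crossings, one on $U$ and one on $V$. Let
$u_\alpha,v_\alpha\in\{0,1\}$ record whether they are occupied, and define
$u_\beta,v_\beta$ likewise. The states come from a generator if and only if, at every
such $c$,
\begin{equation}\label{corner}
u_\alpha+v_\alpha=u_\beta+v_\beta\le1 .
\end{equation}
The generator is then unique, since it contains $c$ exactly when these sums vanish.

For uniform states (\ref{corner}) reads $u_\alpha+v_\alpha\le1$. If $c$ is initial then its
neighbours are final, so $U$ and $V$ cannot both be off. If $c$ is final they cannot both be
on. Hence uniform generators are solutions. Give the values $1$ and $0$ to on and off. Then
$\sum n_UU$ goes from $x$ to $x'$ if and only if the state of each stretch of $U$ drops by
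$n_U$, for all $U$. This proves (1).

By (\ref{corner}), the state changes across $c$ in $U$ if and only if it does so in $V$.
Around each polygon it changes an even number of times. So the edges at which it changes
form a subgraph with all valences even. Under the assumptions of (2) this subgraph lies in
a forest, so it has no edges.\done{generators}

A solution $y$ contains all the initial corners of $U$ exactly when $U\in y$ and
$y\setminus\{U\}$ is a solution. Lemmas~\ref{tiles}, \ref{bands} and~\ref{generators} thus
give the result on which the paper rests.

\begin{teo}\label{complex}
$M(G)$ is a sutured handlebody, and $\SFH(M(G),\es_G)$ is the homology of a complex $C(G)$
which is freely generated over $\Z$ by the solutions of $G$, with
$$\partial y=\sum_{U\in y,\ y\setminus\{U\}\ {\rm a\ solution}}\pm\,(y\setminus\{U\}).$$
\end{teo}

\paragraph{Forbidden sets.}
Constraints on more than two vertices can be imposed up to quasi-isomorphism. The device is
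a form of the known passage from a simplicial complex to a bipartite graph~\cite{NR}. Let
$G_0$ be a labelled graph with vertex set $A$, and let $\mathcal F$ be a family of non-empty
subsets of $A$, called {\em forbidden}. Form $G$ by adding, for each $F\in\mathcal F$, a
vertex $w_F$ joined by a cover edge to each element of $F$. Call a solution of $G$
{\em clean} if it contains no forbidden set. A clean solution contains every $w_F$.

\begin{lem}\label{clean}
The clean solutions span a subcomplex $C'(G)$, and the inclusion $C'(G)\to C(G)$ induces an
isomorphism in homology, with any coefficients.
\end{lem}

\proofof{clean}
A solution contained in a clean one is clean, so $C'(G)$ is a subcomplex. Filter the
quotient by the cardinality of $y\cap A$. The associated graded complex splits according to
the set $y\cap A$. In each summand the $w_F$ with $F\subset y\cap A$ may be present or absent
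freely, and the others must be present. At least one $w_F$ is free, so the summand is the
mapping cone of an isomorphism. Hence the quotient is acyclic.\done{clean}

\paragraph{From handlebodies to knots.}
The following is proved in Section~\ref{proofs}.

\begin{prop}\label{seifert}
Let $\HH$ be $\HH(G)$, or $\HH(G)$ with an open disc removed from one polygon. One can
construct in polynomial time a diagram of a knot $K\subset S^3$, together with a Seifert
surface $S$ of genus at least $2$, such that
$$\HFK(K,g(S);\Z)\cong\SFH(M(\HH);\Z).$$
\end{prop}

\section{Torsion in knot Floer homology}\label{sec:torsion}

\proofof{main:torsion}
We may assume $\widetilde H_*(X;\Z)\neq0$. Let $G_0$ have the vertices of $X$ and no edges,
and forbid the minimal non-faces of $X$. The clean solutions of the resulting graph $G$
correspond to the faces of $X$, including the empty one. By Theorem~\ref{complex}, $C'(G)$
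is the augmented chain complex of $X$, except possibly for the signs of the differential.

Regard the faces of $X$ as vertices of the cube $[0,1]^A$. The cubical subcomplex which they
span is star-shaped about the origin. Both differentials square to zero, so the ratio of
their signs is a $1$-cocycle on this subcomplex with values in $\{\pm1\}$. It is therefore a
coboundary, and changing the signs of some generators identifies the two complexes. By
Lemma~\ref{clean},
$$\SFH(M(G),\es_G)\cong\widetilde H_*(X;\Z).$$
Proposition~\ref{seifert} makes this group a summand of $\HFK(K,g;\Z)$, where $g=g(S)\ge2$.
Knot Floer homology vanishes above the genus, so $g=g(K)$.

By \cite[Corollary 4.5]{OSknot}, $\HFK(K,g)$ is isomorphic to the summand
$T=\HF^+(S^3_0(K),g-1)$ of $\HF^+(S^3_0(K))$. Consider the exact sequence of
$\Z[U]$-modules \cite[Theorem 9.1]{OSprop}
$$\HF^+(S^3)\longrightarrow\HF^+(S^3_0(K))\longrightarrow\HF^+(S^3_{+1}(K)).$$
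The operator $U$ is surjective on $\HF^+(S^3)$ and nilpotent on the finitely generated
group $T$. So the first map has zero component in $T$, and the second map is injective
on $T$. For the last assertion of the theorem take $X$ to be a Moore
space.\done{main:torsion}

\section{Constraint logic and computation of Floer homology}\label{sec:hfk}

In this section and the next, coefficients are in $\F$ unless $\Z$ is specified.

\paragraph{Constraint graphs.}
A {\em constraint graph} is a trivalent graph without loops whose edges have weight $1$ or
$2$, the weights at each vertex being $(2,2,2)$ or $(2,1,1)$. An orientation is {\em legal}
if the edges entering each vertex have total weight at least $2$. A {\em move} reverses one
edge of a legal orientation and must give a legal orientation. An {\em instance} consists of
a constraint graph, a legal orientation $o_0$ and an edge $e_0$. It is {\em positive} if some
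sequence of moves starting from $o_0$ reverses $e_0$, and {\em negative} otherwise. Hearn and
Demaine~\cite{HD} proved that deciding whether an instance is positive is PSPACE-complete.

Fix an instance, and let $\ell_0$ be the half of $e_0$ which is its tail in $o_0$. Define a
labelled graph $G_0$ as follows. Its vertices are the half-edges of the constraint graph and
one more vertex $\sigma$. The two halves of each edge are joined by a cover edge, and
$\sigma$ is joined to $\ell_0$ by an exclusion edge. At a vertex of type $(2,2,2)$, forbid
the set of all three half-edges. At a vertex of type $(2,1,1)$, forbid the two pairs which
contain the half-edge of weight $2$. From now on $G$ is the graph obtained by adding the
vertices $w_F$.

An orientation is legal exactly when its set of tails contains no forbidden set. For a legal
$o$, let $x_o$ consist of the tails of $o$ and all the $w_F$. This is a clean solution which
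contains no other solution, so it is a cycle. The clean solutions obtained by adding one
vertex to $x_o$ are of two kinds.
\begin{enumerate}
\item[(a)] The sets $y=x_o\cup x_{o'}$, where $o'$ is obtained from $o$ by a move. Indeed,
adding the head of an edge gives a clean solution exactly when reversing that edge is legal.
The solutions contained in $y$ are $y,x_o,x_{o'}$, and $\partial y=x_o+x_{o'}$.
\item[(b)] The set $y=x_o\cup\{\sigma\}$, provided $e_0$ is reversed in $o$. The solutions
contained in $y$ are $y$ and $x_o$, and $\partial y=x_o$.
\end{enumerate}

\begin{lem}\label{forest}
The sets $x_o$ and the sets of types {\rm(a)} and {\rm(b)} span forests in $G$.
\end{lem}

\proofof{forest}
The half-edges and the $w_F$ belonging to one vertex of the constraint graph span a tree,
which is a star or a path. Our sets contain both ends of at most one further edge of $G$,
and that edge joins two different trees.\done{forest}

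\begin{lem}\label{class}
The class of $x_{o_0}$ in the homology of $C(G)$ vanishes if and only if the instance is
positive.
\end{lem}

\proofof{class}
By (a), moves do not change the class of $x_o$. By (b), this class vanishes once $e_0$ is
reversed. Suppose the instance is negative. Let $f:C'(G)\to\F$ take the value $1$ on the
$x_o$ with $o$ reachable from $o_0$, and $0$ on all other generators. If such an $x_o$
appears in the boundary of a clean solution $y$, then $y$ is of type (a), and
$f(\partial y)=1+1=0$. So $f$ is a cocycle with $f(x_{o_0})=1$, and Lemma~\ref{clean}
concludes the proof.\done{class}

\paragraph{Reading one class from two ranks.}
Proposition~\ref{seifert} involves the sum of the Floer groups over all Euler structures,
whereas we control only one of them. We will compare two diagrams for which all the
unwanted contributions agree.

\proofof{main:hfk}
Put $x=x_{o_0}$. Form $G^*$ by adding to $G$ a vertex $Q$, joined to each vertex $V\notin x$
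by as many exclusion edges as the valence of $V$ in $G$, which is positive. Order the edges
at $V$ so that old and new ones alternate. Let $\HH^*=\HH(G^*)$, and let $\HH^\circ$ be
obtained from it by removing a disc from the polygon $Q$. The two diagrams have the same
generators. By Lemma~\ref{tiles} their differentials $\partial^*$ and $\partial^\circ$ differ
only by the contribution of the tile $Q$.

Suppose all the stretches of $Q$ are on in some generator. Each stretch of a polygon
$V\notin x$ of $G$ is adjacent to a corner shared with $Q$, so it is off by (\ref{corner}).
By Lemmas~\ref{forest} and~\ref{generators}(2) the generator is uniform. It is a solution
which contains $Q$ and lies in $x\cup\{Q\}$, so it equals $z=x\cup\{Q\}$.

Tiles other than $Q$ do not change the stretches of $Q$. Hence the complex of $\HH^\circ$ is
a direct sum $C_1\oplus\F z$, where $C_1$ is spanned by all the other generators. The complex
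of $\HH^*$ differs from it only in that $\partial^*z=x$. The uniform generators in $C_1$ span
a direct summand isomorphic to $C(G)$. By Lemma~\ref{class},
$$\dim\SFH(M(\HH^\circ))-\dim\SFH(M(\HH^*))=
\begin{cases}0&\text{if the instance is positive,}\\ 2&\text{if it is negative.}\end{cases}$$
By Proposition~\ref{seifert} and universal coefficients, two computations of knot Floer
homology decide the instance. This proves hardness.

For the upper bound, convert a knot diagram into a grid diagram of polynomial size $n$. The
complex of~\cite{MOS} has $n!$ generators, and its gradings and matrix entries are
computable in polynomial time. Its homology is $\HFK(K)$ tensored with $n-1$ copies of a
fixed graded plane. The rank of a matrix over $\F$ is computable in space polylogarithmic in
the size of the matrix~\cite{Mu}, which here is polynomial in $n$. Dividing Poincar\'e
polynomials gives the required dimensions.\done{main:hfk}

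\section{Tightness of contact structures}\label{sec:tight}

We keep the instance and the graph $G$ of Section~\ref{sec:hfk}. We will realize each cycle
$x_o$ by a contact structure, and each move by an isotopy. Contact manifolds have convex
boundary, divided by the sutures. We write $-M$ for $M$ with the orientations of both the
manifold and the sutures reversed.

\paragraph{Contact handles.}
We need three known facts.
\begin{enumerate}
\item[(C1)] The invariant $\EH(\xi)\in\SFH(-W)$ of a contact structure on $W$ vanishes if
$\xi$ is overtwisted. A product sutured handlebody has exactly one tight contact structure
up to isotopy, and its invariant is non-zero. See~\cite{HKM09}; uniqueness follows from the
case of the ball~\cite{El} by cutting along product discs.
\item[(C2)] A sutured handlebody of genus at least $2$ which carries a tight contact
structure is taut~\cite{HKM00}.
\item[(C3)] Let $p$ be a crossing of curves $\alpha_p,\beta_p$ in an admissible diagram
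$\HH$. Suppose a proper arc of $\Sigma$ meets $\alpha\cup\beta$ only at $p$, where it passes
through the two initial quadrants. Cut $\Sigma$ along this arc and erase $\alpha_p$ and
$\beta_p$. We say that the resulting diagram $\HH'$ is obtained by {\em removal at} $p$. Then
$-M(\HH)$ is obtained from $-M(\HH')$ by attaching a contact 2-handle along the curve
$\lambda_p$ formed by what remains of $\alpha_p$ in $R_-$ and of $\beta_p$ in $R_+$. The
chain map $x\mapsto x\cup\{p\}$ sends the invariant of any contact structure on $-M(\HH')$ to
that of its extension over the handle. This is the description of the contact 2-handle map
given by Juh\'asz and Zemke~\cite{JZ}.
\end{enumerate}

In each stretch of $\HH(G)$ mark one final corner whose two neighbours also lie in the
stretch. Distinct marked corners lie on distinct curves. The initial quadrants at a marked
corner lie outside the polygons, so removal is possible there, along a short arc. For a set
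$y$ of vertices of $G$, let $\HH_y$ be obtained from $\HH(G)$ by removal at the marked corners
of all the polygons not in $y$. Put $W_y=-M(\HH_y)$ and $W=-M(G)$.

The tiles of $\HH_y$ are the polygons in $y$, so Lemma~\ref{tiles} applies to it. By
Lemma~\ref{bands}, $W_y$ is a handlebody. The generators of $\HH_y$ correspond to those of
$\HH(G)$ which contain all the removed corners, that is, to those in which every polygon
outside $y$ is entirely off.

The curves $\lambda_p$, for $p$ marked, are pairwise disjoint on $\partial W_\emptyset$. By
(C3), $W_y$ is obtained from $W_\emptyset$ by attaching the handles which belong to the
polygons in $y$. So for $y\subset y'$ a contact structure on $W_y$ has an extension to
$W_{y'}$. Extension is transitive up to isotopy, because the handles are disjoint. On the
invariants it is induced by the inclusion of generators.

\begin{lem}\label{pieces}
If $y=x_o$, or $y$ is of type {\rm(a)}, then $W_y$ is a product. If $y$ is of type {\rm(b)},
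then every contact structure on $W_y$ is overtwisted.
\end{lem}

\proofof{pieces}
By Lemmas~\ref{forest} and~\ref{generators}(2), the generators of $\HH_y$, in all Euler
structures together, are the solutions contained in $y$. These were listed in
Section~\ref{sec:hfk}. By Lemma~\ref{tiles}, $\SFH(-W_y;\Z)$ is $\Z$ in the first two cases
and $0$ in the third. Now apply (J3) and (C2). The genus of $W_y$ is at least $2$, because at
least two 2-handles have been removed from $W$.\done{pieces}

For a legal orientation $o$, let $\xi_o$ be the extension to $W$ of the tight contact
structure on the product $W_{x_o}$.

\begin{prop}\label{dichotomy}
If the instance is positive then $\xi_{o_0}$ is overtwisted. If it is negative then
$\EH(\xi_{o_0})\neq0$, so $\xi_{o_0}$ is tight.
\end{prop}

\proofof{dichotomy}
By (C1) and (C3) we have $\EH(\xi_o)=[x_o]$. The second assertion therefore follows from
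Lemma~\ref{class}.

Let $o$ and $o'$ differ by a move, and put $y=x_o\cup x_{o'}$. Extend to $W_y$ the tight
structures on $W_{x_o}$ and on $W_{x_{o'}}$. The invariants of the extensions are $[x_o]$ and
$[x_{o'}]$, which are non-zero in the homology of $\HH_y$. So both extensions are tight.
Since $W_y$ is a product they are isotopic, and hence so are $\xi_o$ and $\xi_{o'}$.

If the instance is positive, it follows that $\xi_{o_0}$ is isotopic to some $\xi_o$ for which
$e_0$ is reversed in $o$. Then $y=x_o\cup\{\sigma\}$ is of type (b), and $\xi_o$ extends a
contact structure on $W_y$. By Lemma~\ref{pieces} it is overtwisted.\done{dichotomy}

\paragraph{Closed manifolds.}
We recall the contact closures of Baldwin and Sivek~\cite{BS1}. Given $(W,\xi)$, take a
connected surface $F$ of positive genus with one boundary circle for each suture. Glue
$F\times[0,1]$, with a standard vertically invariant contact structure, to $W$ along the
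sutures. The result has two convex boundary components. Each is a copy of a closed surface
$R$, with a non-separating annulus as its negative region. Joining them by a vertically
invariant $R\times[0,1]$ gives a closed contact manifold which contains $(W,\xi)$. It is
called a {\em contact closure} of genus $g(R)$. We use their results in the following form.
\begin{enumerate}
\item[(C4)] Suppose $(W,\xi)$ is obtained from the tight product $S\times[0,1]$ by attaching
contact 2-handles. Let $g\ge2$ be such that $S\times[0,1]$ has a closure of genus $g$. If
$\EH(\xi)\neq0$, then the contact closures of $(W,\xi)$ of genus $g$ are tight.
\end{enumerate}
Indeed, the monopole contact class of such a closure, with local coefficients, is the image
of a generator of the sutured monopole homology of the product under the handle maps, and it
is the invariant of $\xi$ defined in~\cite{BS1}. By the main theorem of~\cite{BS2} this
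invariant is non-zero when $\EH(\xi)$ is. The monopole contact class of an overtwisted closed
manifold vanishes.

It remains to control sizes, which is done in Section~\ref{proofs}.

\begin{lem}\label{size}
From an instance one can construct in polynomial time a partial open book for
$(W,\xi_{o_0})$, and an open book for a contact closure of it whose genus is as in {\rm(C4)}.
\end{lem}

\proofof{main:tight}
If the instance is positive, $(W,\xi_{o_0})$ is overtwisted by Proposition~\ref{dichotomy}.
So its invariant vanishes and the closure of Lemma~\ref{size} is overtwisted. If the instance
is negative, the invariant is non-zero, and both manifolds are tight by (C1) and (C4). Since
PSPACE is closed under complement, all three problems are PSPACE-hard.\done{main:tight}

\section{Two examples}\label{sec:example}

We first compare Theorem~\ref{complex} with a known computation. Let $G$ be a cycle of
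$n\ge3$ exclusion edges. Then $M(G)$ is a solid torus, and $C(G)$ is the augmented chain
complex of the complex of independent sets of the cycle. This complex is homotopy equivalent
to a wedge of two spheres if $3$ divides $n$, and to one sphere otherwise~\cite{Ko}. By
(\ref{corner}) there are exactly two non-uniform generators, and each is alone in its Euler
structure. So the ranks of the Floer groups are $(1,2,1)$ or $(1,1,1)$. These are the ranks
found in~\cite{Ju10} for a solid torus with six longitudinal sutures, and for one with two
sutures which each wind three times along the core.

Next let $X$ be the projective plane with vertices $1,\dots,6$ and triangles
$$123,\ 134,\ 145,\ 156,\ 126,\ 235,\ 245,\ 246,\ 346,\ 356.$$
Its minimal non-faces are the other ten triples, and each vertex lies in five of them. The
graph $G$ of Section~\ref{sec:torsion} has $16$ vertices and $30$ edges. Thus $\HH(G)$ is made
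of six $30$-gons and ten $18$-gons, and $M(G)$ is a handlebody of genus $15$ with
$$\SFH(M(G),\es_G;\Z)\cong\Z/2 .$$
The coefficient of $\es_G$ in the Reidemeister torsion is zero, so this group is invisible to
torsion. Proposition~\ref{seifert} turns it into a summand of the knot Floer homology of a
knot in $S^3$.

\section{Main proofs}\label{proofs}

\proofof{tiles}
Let $D=\sum n_UU$ go from $x$ to $x'$. At a corner $p$ which belongs to $U$ only, we have
$n_U=\pm(x(p)-x'(p))$. So there is no non-zero periodic domain, and $\HH$ is admissible.
Moreover, if $D$ is non-negative then each $n_U$ is $0$ or $1$. Two tiles with a common corner
occupy opposite quadrants there, so they cannot both occur in $D$: the difference
$x-x'$ would be $\pm2$ at that corner. Hence $D$ is a disjoint union of tiles. Their initial
corners lie in $x\setminus x'$ and their final corners in $x'\setminus x$.

By Lipshitz's formula \cite[Corollary 4.10]{Li}, the index of $D$ is its Euler measure plus
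its average multiplicities at the points of $x$ and of $x'$. A tile with $2k$ corners
contributes $(1-k/2)+2k/4=1$. So the non-negative domains of index one are single tiles. An
embedded polygon with convex corners, containing no other point of $x$, has holomorphic count
$\pm1$ \cite[Lemma 9.11]{Ra}. Finally, if all the initial corners of $U$ belong to $x$, then
the sides of $U$ lie on distinct curves, so $x_U$ is a generator.\done{tiles}

\proofof{seifert}
We embed $M=M(\HH)$ in $S^3$ and drill tunnels in its exterior until the exterior becomes a
product.

{\it The embedding.} Write $\Sigma_0$ as a disc with bands. Embed it in $S^3$ by plumbing one
Hopf band for each band, in succession, along chords of the disc. The image is a fibre
surface~\cite{St}. By Lemma~\ref{bands} this embeds $M=\Sigma_0\times[0,1]$. Its exterior $N$
is a product for the sutures $\gamma_0=\partial\Sigma_0\times\{1/2\}$. The actual sutures
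$\gamma$ differ from $\gamma_0$ by one band surgery for each curve of $\HH$.

{\it The effect of a tunnel.} Suppose a disc in $\partial N$ meets the sutures in three
parallel arcs $t_1b_1,t_2b_2,t_3b_3$, with the $t_i$ on top. Let $a$ be an arc from the first
to the third which crosses the second once. Push its interior into $N$ and transfer a
neighbourhood of it from $N$ to $M$. The trace of the push gives a disc $\Delta$ in the drilled
manifold, whose boundary runs along $a$ and back along the tube.

The two ends of $a$ lie in regions of opposite signs. So we can join the sutures along the
tube by two arcs making a half-twist, in either direction, in such a way that
$\partial\Delta$ crosses the sutures once on the tube. Then the cocore of the tube is a product
disc for the enlarged $M$, and $\Delta$ is a product disc for the drilled $N$.

Decomposing along $\Delta$ gives back $N$ with new sutures. For one direction of the
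half-twist, the strand from $t_1$ to $b_3$ misses $\Delta$. The strands from $b_1$ to $t_3$ and
from $b_2$ to $t_2$ are cut and rejoined, and we obtain $t_1b_3,b_1b_2,t_2t_3$. The other
direction gives $t_3b_1,t_1t_2,b_2b_3$. So a tunnel lets us replace three parallel arcs by
either of the two other triples of parallel arcs with the same ends. This is the bypass move
of~\cite{Ho00}. Each of the two copies of $\Delta$ is crossed by a single suture, so we can
shrink them and keep later tunnels away from them.

{\it Undoing the surgeries.} Choose a generator of $\HH$. At each of its points $p$, take a
short path to $\partial\Sigma_0$ in a quadrant lying outside the polygons. The copies of this
path in $\Sigma_0\times\{0,1\}$, joined by a vertical segment and prolonged slightly past $p$,
form an arc in $\partial N$. A neighbourhood of the arc meets $\gamma$ in five parallel arcs
$t_ib_i$. They are the two sides of the band along the $\alpha$-arc through $p$, an arc of
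$\gamma_0$, and the two sides of the band along the $\beta$-arc through $p$. Three tunnels
change them successively into
\begin{align*}
&t_1t_2,\quad t_3b_1,\quad b_2b_3,\quad t_4b_4,\quad t_5b_5;\\
&t_1t_2,\quad t_3b_1,\quad t_4b_2,\quad t_5b_3,\quad b_4b_5;\\
&t_1t_2,\quad b_1b_2,\quad t_3b_3,\quad t_4t_5,\quad b_4b_5.
\end{align*}
Both bands have now been cut across, which undoes the two surgeries up to isotopy. Each curve
contains exactly one point of the generator, so doing this at every $p$ restores $\gamma_0$.

The drilled exterior thus decomposes along product discs into the product $(N,\gamma_0)$. So it
is itself a product $S_0\times[0,1]$, with $S_0$ connected. Its complement $S^3(S_0)$ decomposes
into $M$ along the cocores of the tubes.

{\it Conclusion.} Choose disjoint arcs in $S_0$ which connect its boundary components in the
pattern of a tree, and plumb a Hopf band along each. If necessary, plumb further pairs of Hopf
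bands to raise the genus, keeping the boundary connected. We obtain a Seifert surface $S$ of a
knot $K$. On the complement, each plumbing is undone by a product disc
decomposition~\cite{Ga}. By (J1) and (J2),
$$\HFK(K,g(S))\cong\SFH(S^3(S))\cong\SFH(M).$$
The embedding of $\Sigma_0$ and the curves $\gamma$ have polynomial complexity. The tunnels are
copies of one fixed local model in disjoint places, and the last plumbings follow disjoint
paths in $S_0$. So a diagram of $K$ is obtained in polynomial time.\done{seifert}

\proofof{size}
Put $x=x_{o_0}$. We first make the tight structure on $W_x$ explicit. Each $U\in x$ is joined
by a cover edge to some $V\notin x$. For a tail, take the other half of its edge. For $w_F$,
take an element of $F$ which is not a tail. The $\alpha$-curve through the corner shared by $U$
and $V$ contains a final corner of $V$. This corner belongs to the unique generator of $\HH_x$,
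and removal is possible there. It erases a side of $U$.

Perform one such removal for each $U\in x$. The resulting diagram has no tiles, so removal is
possible at all the remaining points of the generator, along disjoint arcs. We are left with a
surface $S$ without curves. Reading backwards, $W_x$ is obtained from the tight product on $S$
by two rounds of contact 2-handles, the handles in each round being disjoint. By (C3) the
resulting structure has invariant $[x]\ne0$, so it is the tight one. A third round, at the
marked corners, gives $(W,\xi_{o_0})$. All the attaching curves are read from $\HH(G)$ and have
polynomial length.

Since $S$ has polynomial size, we can take the genus in (C4) to be polynomial. Subdivide $F$
and $R$ by Legendrian graphs into polynomially many discs, each containing one dividing arc. As
in a contact cell decomposition~\cite{Gi}, this expresses the attachment of $F\times[0,1]$ and
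$R\times[0,1]$ by a bounded number of further rounds of contact handles. To identify $R$ with
the two boundary components, cut each along its dividing curves and put the pieces in standard
polygonal form. This gives identifications of polynomial complexity.

Now attach all the 1-handles first, and push the attaching curves of each round off the
2-handles of the earlier rounds. Each face of a contact 2-handle is a disc crossed by one
suture, so this creates no new intersections with the sutures. It replaces each passage over a
face by a path along an earlier attaching curve. Lengths are therefore multiplied by a
polynomial factor for each round, and the number of rounds is bounded.

We obtain a product sutured handlebody with disjoint attaching curves, each consisting of an arc
in $R_+$ and an arc in $R_-$. These are the page, the arcs, and their images under the
monodromy~\cite{HKM09}. For the closed manifold, we finally discard the 2-handles which cancel
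all but one of the 3-handles. The remaining arcs form a basis.\done{size}

\end{document}
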